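\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\L{\mathcal{L}}
\def\LL{\mathbb{L}}
\def\W{\mathcal{W}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\B{\mathcal{B}}
\def\K{\mathcal{K}}
\def\HH{\mathcal{H}}
\def\gopt{\gamma_{\mathrm{opt}}}
\def\gent{\gamma_{\mathrm{ent}}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\tr{\operatorname{tr}}
\def\vol{\mathrm{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Contact Anosov flows and the optimal essential spectral radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tsujii computed the essential spectral radius of transfer operators for contact Anosov flows on an anisotropic Sobolev space, and expected that no Banach space gives a smaller value. We settle this question in dimension three: his value is optimal if and only if the effective damping function is cohomologous to a constant. In every dimension we prove an explicit bound involving entropy, which is strictly below his value for an open dense set of cocycles and for an open dense set of flows.
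\end{abstract}

\maketitle

\section{Introduction}
Let $F^t:M\to M$ be a contact Anosov flow, for instance the geodesic flow of a closed negatively curved manifold, and let $g^t$ be a smooth multiplicative cocycle over it. Our subject is the group of transfer operators
\[
\L^tu=g^t\cdot u\circ F^t .
\]
Exponential decay of correlations is due to Dolgopyat \cite{Do} and Liverani \cite{Li}. Tsujii \cite{T1,T2} then constructed Hilbert spaces on which, for large $t$, the essential spectral radius of $\L^t$ is $\Lambda^t$, where
\[
\Lambda=\lim_{t\to\infty}\ \sup_{M}\Big(|g^t|\cdot|\det DF^t|_{E_u}|^{-1/2}\Big)^{1/t}.
\]
He expected this value to be the best possible among all Banach spaces of distributions \cite[\S2]{T2}. The same threshold appears in the work of Nonnenmacher and Zworski \cite{NZ} and, as the right edge of the first band of resonances, in that of Faure and Tsujii \cite{FT} and of Ceki\'c and Guillarmou \cite{CG}. To our knowledge it has remained the best explicit high-frequency bound for these flows; see \cite{Moy} for a recent account. For a model built from open expanding maps, Faure and Weich \cite{FW} improved the analogous bound in some range of parameters.

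We show that $\Lambda$ is rarely optimal, and in dimension three we determine exactly when it is. For example, for the geodesic flow of a negatively curved surface and $g^t\equiv1$, it is optimal only in constant curvature.

The reason is that $\Lambda$ sees only the least damped orbits. Unless all orbits are damped equally, these form a fractal set, and a wave of frequency $\omega$ should not be able to stay on that set for a long multiple of the time $\log\omega$. In dimension three we prove this with the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}. This strategy, including the division of words according to how often they visit the damped region, comes from work on eigenfunctions and damped waves on surfaces \cite{DJ,Ji,DJN}. We carry it out for transfer operators of Dolgopyat's type, without microlocal analysis; for Schottky groups, such operators were combined with the uncertainty principle by Dyatlov and Zworski \cite{DZ}. In higher dimensions we instead interpolate in the cocycle, in the manner of Stein, between Tsujii's theorem and the elementary pressure bound. The outcome is a counterpart of the pressure conditions for damped waves in \cite{Sc,No}.

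\section{The main results}
Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $2d+1$, with a $C^\infty$ contact form $\alpha$. Let $F^t$ be the flow of the Reeb field $X$. We assume that it is Anosov: there is an invariant splitting $TM=\R X\oplus E_s\oplus E_u$, and $\|DF^t|_{E_s}\|$ and $\|DF^{-t}|_{E_u}\|$ are $O(\lambda_0^{-t})$ as $t\to\infty$ for some $\lambda_0>1$. The flow preserves $\vol=|\alpha\wedge(d\alpha)^d|$ and is therefore transitive. Every smooth multiplicative cocycle has the form
\[
g^t=\exp\int_0^tV\circ F^s\,ds,\qquad V\in C^\infty(M,\mathbb C),
\]
so that $\L^t=e^{tA}$ with $A=X+V$. We define the H\"older functions
\[
J=\partial_t\big|_{t=0}\log|\det DF^t|_{E_u}|,\qquad D=\re V-\tfrac12J,
\]
and call $D$ the \emph{damping function}. The letter $\mu$ always denotes an invariant probability measure, $h(\mu)$ is its entropy, and $\mu(D)=\int D\,d\mu$. Then
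\[
\gamma_0:=\log\Lambda=\max_\mu\mu(D).
\]
A measure attaining this maximum is called \emph{maximizing}. By Liv\v sic's theorem, all $\mu$ are maximizing if and only if $D$ is cohomologous to a constant.

The quantity we study is
\[
\gopt=\inf\ t^{-1}\log\rho_{\mathrm{ess}}(\L^t:B\to B).
\]
The infimum is over all $t>0$ and all $\L^t$-invariant Banach spaces $B$ with continuous inclusions $C^\infty(M)\subset B\subset\mathcal D'(M)$. The main theorem of \cite{T2} gives
\begin{equation}\label{tsujii}
\gopt\le\gamma_0,
\end{equation}
and the expectation stated there is that equality always holds.

\begin{theorem}\label{th:three}
Suppose $\dim M=3$. If $D$ is cohomologous to a constant, then $\gopt=\gamma_0$. Otherwise $\gopt<\gamma_0$.
\end{theorem}

The function $J$ is cohomologous to a constant exactly when the normalized volume is the measure of maximal entropy. Hence the entropy rigidity theorems of Foulon \cite{Fo} and Katok \cite{Ka} give the following.

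\begin{corollary}
Suppose $\dim M=3$ and $g^t\equiv1$. Then $\gopt<\gamma_0$ unless, up to finite covers, $F^t$ is conjugate to the geodesic flow of a surface of constant negative curvature. For the geodesic flow of a negatively curved surface, $\gopt=\gamma_0$ if and only if the curvature is constant.
\end{corollary}

In arbitrary dimension we sharpen \eqref{tsujii} explicitly.

\begin{theorem}\label{th:ent}
For every contact Anosov flow and every $V$,
\[
\gopt\le\gent:=\max_\mu\Big(\mu(D)-\max\big\{0,\ \tfrac12\mu(J)-h(\mu)\big\}\Big).
\]
\end{theorem}

The maximum is attained because entropy is upper semicontinuous. Consequently $\gent<\gamma_0$ if and only if
\begin{equation}\label{thin}
h(\mu)<\tfrac12\mu(J)\quad\text{for every maximizing measure }\mu .
\end{equation}

\begin{theorem}\label{th:gen}
In any dimension, the inequality $\gent<\gamma_0$ holds
\begin{enumerate}
\item for an open dense set of $V\in C^\infty(M,\mathbb C)$, when the flow is fixed;
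\item for a $C^\infty$-open and dense set of contact forms with Anosov Reeb flow, when $V$ is fixed (for instance $V=0$).
\end{enumerate}
\end{theorem}

For each $\gamma>\gopt$, Proposition \ref{pp:res} below provides a Hilbert space on which $\L^t$ is a finite rank semigroup up to an error $O(e^{\gamma t})$. Thus, whenever $\gopt<\gamma_0$, some half-plane $\re z>\gamma_0-\epsilon$ contains only finitely many Ruelle--Pollicott resonances. The correlations of smooth functions then have a finite expansion with remainder $O(e^{(\gamma_0-\epsilon)t})$.

\begin{remark}
The first assertion of Theorem \ref{th:three} holds in all dimensions. We do not know whether the second does. Nor do we determine $\gopt$ when it is smaller than $\gamma_0$. The generic high-frequency threshold conjectured in \cite{FW} is $\frac12\Pr(2\re V-2J)$, where $\Pr$ is the topological pressure.
\end{remark}

The paper is arranged as follows. Section \ref{s:res} relates $\gopt$ to resolvent estimates. Section \ref{s:markov} reduces the strict inequality in Theorem \ref{th:three} to a contraction estimate. That estimate is proved in Section \ref{s:damp}, using bounds on oscillatory sums from Section \ref{s:osc}. Sections \ref{s:ent} and \ref{s:gen} prove Theorems \ref{th:ent} and \ref{th:gen} and are independent of Sections \ref{s:markov}--\ref{s:damp}. Section \ref{s:low} treats the case of equality.

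\section{Reduction to resolvent estimates}\label{s:res}
We write $H^N$ for the Sobolev spaces on $M$, on each of which $\L^t$ is a strongly continuous group. Put $s_0=\|V\|_\infty+2$. The resolvent $R(z)=\int_0^\infty e^{-zt}\L^t\,dt$ converges on $L^2$ for $\re z>s_0-2$. It continues meromorphically to any right half-plane as an operator $H^N\to H^{-N}$, with $N$ depending on the half-plane, and its polar parts have finite rank \cite{FS,DG}. The poles are the \emph{resonances}.

\begin{proposition}\label{pp:res}
{\rm(1)} Let $\gamma>\gopt$. Then there is a Hilbert space $H^N\subset\HH\subset H^{-N}$, containing $C^\infty(M)$ densely, on which $(\L^t)_{t\ge0}$ is a strongly continuous semigroup with
\[
\|\L^t(1-\Pi)\|_{\HH}\le Ce^{\gamma t}\qquad(t\ge0)
\]
for a finite rank projection $\Pi$ commuting with it. In particular, only finitely many resonances satisfy $\re z>\gamma$.

{\rm(2)} Let $\gamma<s_0-1$. Suppose $\|R(z)\|_{H^N\to H^{-N}}\le C|z|^N$ whenever $\gamma\le\re z\le s_0$ and $|\im z|$ is large. Then $\gopt\le\gamma$.
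\end{proposition}

\begin{proof}
Call $\gamma'$ \emph{admissible} if, for some $N$, there is a closed subspace $Z\subset H^N$ of finite codimension with
\[
\|\L^tu\|_{H^{-N}}\le Ce^{\gamma't}\|u\|_{H^N}\qquad(u\in Z,\ t\ge0).
\]
We first show that the conclusion of (1) then holds for all $\gamma>\gamma'$, so that $\gopt\le\gamma'$. Take $\gamma''\in(\gamma',\gamma)$, and let $\HH_0$ consist of those $u\in H^{-N}$ for which
\[
\|u\|_{\HH_0}^2=\int_0^\infty e^{-2\gamma''t}\|\L^tu\|_{H^{-N}}^2\,dt<\infty .
\]
This Hilbert space is continuously embedded in $H^{-N}$. On it, $\L^t$ is strongly continuous with norm at most $e^{\gamma''t}$. Give $\HH_0+H^N$ the quotient norm of $\HH_0\oplus H^N$, and let $\HH$ be the closure of $C^\infty(M)$ in it. As $Z\subset\HH_0$, the inclusion of $\HH_0$ in the sum has finite codimension, and hence closed range. So $\|\L^t\|\le Ce^{\gamma''t}$ on a closed subspace of $\HH$ of finite codimension, and the essential growth bound on $\HH$ is at most $\gamma''$. The structure theorem for quasi-compact semigroups \cite[Theorem V.3.1]{EN} now gives $\Pi$.

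(1) Choose $B$, $t_0$ and $\gamma'<\gamma$ with $\rho_{\mathrm{ess}}(\L^{t_0}|_B)<e^{\gamma't_0}$. By continuity of the inclusions and the Banach--Steinhaus theorem, $H^N\subset B\subset H^{-N}$ for some $N$. There is a finite rank spectral projection $P$ on $B$ with $\|\L^{nt_0}(1-P)\|\le Ce^{\gamma'nt_0}$. Thus $\gamma'$ is admissible, with $Z=H^N\cap\ker P$.

(2) Only finitely many resonances have $\re z\ge\gamma$. Take $\gamma'$ slightly larger than $\gamma$ and not the real part of a resonance. Enlarge $N$ if necessary and put $k=N+2$. For $u\in H^{N+k}$, Laplace inversion gives
\[
\L^tu=\frac1{2\pi i}\int_{\re z=s_0-1}e^{zt}(s_0-z)^{-k}R(z)(s_0-A)^ku\,dz .
\]
Let $Z$ consist of those $u$ for which $R(z)(s_0-A)^ku$ has no pole in $\re z>\gamma'$. It is closed and has finite codimension. Moving the contour to $\re z=\gamma'$ shows that $\gamma'$ is admissible.
\end{proof}

\section{Transfer operators on a Markov section}\label{s:markov}
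In Sections \ref{s:markov}--\ref{s:damp} we assume $\dim M=3$. The exponent $a\in[9/10,1)$ will be chosen at the end. Constants $C$ may depend on $a$, but not on words or frequencies. The constants implicit in $\asymp$ do not depend on $a$ either.

\subsection{Coordinates}
By Hurder and Katok \cite{HK}, the weak stable and weak unstable bundles are $C^{1+a}$ for every $a<1$. So are $E_s$ and $E_u$, which are their intersections with $\ker\alpha$. We take a Markov section whose rectangles are products of intervals \cite{Ra1,Ra2}. It is described by a finite strongly connected directed graph, whose edges we call letters, with the following properties.
\begin{itemize}
\item[(M1)] Each vertex $i$ has a $C^{1+a}$ embedding $\pi:U_i\times S_i\to M$ transverse to $X$. Here $U_i$ is a copy of $[0,1]$ and $S_i\ni0$ is a closed interval of length one. Vertical segments go into stable leaves, horizontal ones into weak unstable leaves, and $U_i\times\{0\}$ into an unstable leaf.
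\item[(M2)] Each letter $w$ from $i$ to $j$ has $C^{1+a}$ embeddings $\phi_w:U_j\to U_i$ and $\psi_w:S_i\to S_j$, and a positive $C^{1+a}$ return time $\tau_w$, with
\begin{equation}\label{return}
F^{\tau_w(x)}\pi(\phi_wx,y)=\pi(x,\psi_wy)\qquad(x\in U_j,\ y\in S_i).
\end{equation}
\item[(M3)] The images of the $\phi_w$ tile $U=\bigsqcup U_i$, and those of the $\psi_w$ tile $S=\bigsqcup S_i$. The orbit segments in \eqref{return} partition $M$ up to a null set.
\end{itemize}
By keeping only the rectangles in one cyclic class, we may assume that the graph is aperiodic.

A \emph{word} is a path $w=e_1\cdots e_n$, of length $|w|=n$. Formula \eqref{return} extends to words, with $\phi_w=\phi_{e_1}\cdots\phi_{e_n}$ and $\psi_w=\psi_{e_n}\cdots\psi_{e_1}$. Let $I_w$ be the image of $\phi_w$, let $\ell_w$ be its length, and put $y_w=\psi_w(0)$.

We have $\pi^*d\alpha=\varrho\,dy\wedge dx$ for a nowhere vanishing $\varrho\in C^a$. Since $\alpha$ vanishes on $E_s\oplus E_u$, Stokes' theorem gives
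\[
\pi^*\alpha=b\,dx,\qquad b(x,y)=\int_0^y\varrho(x,y')\,dy'.
\]
Pulling back $\alpha$ by \eqref{return}, we get $\tau_w'(x)+b(\phi_wx,y)\phi_w'(x)=b(x,\psi_wy)$. Evaluation at $y=0$ and differentiation in $y$ give, respectively,
\begin{equation}\label{contact}
\tau_w'(x)=b(x,y_w),\qquad \varrho(\phi_wx,y)\,\phi_w'(x)=\varrho(x,\psi_wy)\,\psi_w'(y).
\end{equation}
Hence $\log|\phi_w'|$ is $a$-H\"older uniformly in $w$, and
\begin{equation}\label{dist}
|\phi_w'(x)|\asymp|\psi_w'(y)|\asymp\ell_w\asymp\exp\Big(-\int J\Big),
\end{equation}
where the integral is over the orbit segment in \eqref{return}. In particular $\ell_{ww'}\asymp\ell_w\ell_{w'}$, and $\ell_w$ lies between two exponentially decaying functions of $|w|$.

\subsection{Vector-valued transfer operators}
Let $\K$ be the Hilbert space dual to $H^1(S)$, and put $G_w(x,y)=g^{\tau_w(x)}(\pi(\phi_wx,y))$. We consider functions $f:U\to\K$ with $f(U_i)\subset H^1(S_i)^*$. For a word $w$ from $i$ to $j$, define $L_wf$ to vanish off $U_j$, and on $U_j$ by
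\[
\langle L_wf(x),k\rangle=e^{-z\tau_w(x)}|\phi_w'(x)|\,\big\langle f(\phi_wx),\ G_w(x,\cdot)\,k\circ\psi_w\big\rangle,\qquad k\in H^1(S_j).
\]
Then $L_{ww'}=L_{w'}L_w$. The empty word acts as the identity. Let $\Delta_w$ be the integral of $D-\gamma_0$ over the segment in \eqref{return} with $x=y=0$.

\begin{lemma}\label{lm:amp}
For $\gamma_0-1\le\re z\le s_0$ we have $L_wf=e^{-i(\im z)\tau_w}c_w$, where
\[
\|c_w\|_{C^a}\le C\,\ell_w^{1/2}\,e^{\Delta_w+(\gamma_0-\re z)\tau_w(0)}\,\|f\circ\phi_w\|_{C^a}.
\]
\end{lemma}
\begin{proof}
We have $\log G_w(x,y)=\sum_k\log G_{e_k}(\phi_{e_{k+1}\cdots e_n}x,\psi_{e_1\cdots e_{k-1}}y)$, and each $\log G_e$ is $C^{1+a}$. By exponential contraction, the first derivatives of $\log G_w$ are bounded, and $\partial_y\log G_w$ is $a$-H\"older in $x$, uniformly in $w$. So $x\mapsto G_w(x,\cdot)/G_w(0,0)$ is bounded in $C^a(U_j;C^1(S_i))$. By \eqref{dist},
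\[
|G_w(0,0)|\asymp\ell_w^{-1/2}e^{\Delta_w+\gamma_0\tau_w(0)}.
\]
The maps $k\mapsto k\circ\psi_w$ are uniformly bounded on $H^1$, because $H^1\subset L^\infty$ and $|\psi_w'|\le C$. Finally, $\tau_w'$ and $\ell_w^{-1}|\phi_w'|$ are bounded in $C^a$ by \eqref{contact}.
\end{proof}

Let $u,v\in C^\infty(M)$. Denote by $\tau^+(x)$ and $\tau^-(x,y)$ the forward and backward return times of $\pi(x,y)$, and set
\begin{align*}
u_z(x,y)&=\int_0^{\tau^+(x)}e^{-zs}(\L^su)(\pi(x,y))\,ds,\\
f_z(x)&=\Big(\int_0^{\tau^-(x,y)}e^{-zs}(vg^s)(F^{-s}\pi(x,y))\,ds\Big)|\varrho(x,y)|\,dy\ \in\K .
\end{align*}
For almost every $y$, the function $\tau^-(\cdot,y)$ equals $\tau_e$ for a single letter $e$. Thus, for bounded $\re z$,
\begin{equation}\label{data}
\sup_x\|u_z(x,\cdot)\|_{H^1}\le C\|u\|_{C^1},\qquad\|f_z\|_{C^a}\le C\|v\|_{C^1}.
\end{equation}
For $\re z>s_0-2$, the pairing $\int vR(z)u\,d\vol$ is an absolutely convergent integral over orbit segments. Sort the segments that meet the section by their itinerary $w$ between the first and last meetings. In flow coordinates $d\vol=|\varrho|\,dx\,dy\,ds$, so we obtain
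\begin{equation}\label{series}
\int vR(z)u\,d\vol=E(z)+\sum_w\int_U\langle L_wf_z(x),u_z(x,\cdot)\rangle\,dx .
\end{equation}
The term $E(z)$ comes from the segments that miss the section. It is entire, and is $O(\|u\|_\infty\|v\|_\infty)$ on vertical strips.

\subsection{Words adapted to a frequency}
For large $\omega$, let $\W$ be the set of words $w$ with $\ell_w\le1/\omega$ such that $\ell_{w'}>1/\omega$ for every proper prefix $w'$. The intervals $I_w$, $w\in\W$, tile $U$, and
\[
\ell_w\asymp\omega^{-1},\qquad\#\W\asymp\omega,\qquad|w|+\tau_w\le C_1\log\omega
\]
with $C_1\ge1$ independent of $a$. Moreover,
\begin{equation}\label{sep}
\#\{w\in\W: y_w\in I\}\le C\quad\text{for every interval $I\subset S$ of length $1/\omega$.}
\end{equation}
Indeed, the image of $\psi_w$ contains $y_w$ and has length $\asymp1/\omega$. If two such images share an interior point, then one word is a suffix of the other, and the lengths of the words differ by $O(1)$. So the images have bounded overlap.

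For $\X\subset\W$ and $f\in C^a(U;\K)$, put
\[
\|f\|_\X^2=\omega^{-1}\sum_{w\in\X}\|f\circ\phi_w\|_{C^a}^2 .
\]
Then $\omega^{-1/2}\|f\|_\infty\le\|f\|_\W\le C\|f\|_{C^a}$. Let $\LL=\sum_{w\in\W}L_w$. The next two sections prove the following estimate.

\begin{proposition}\label{pp:main}
Suppose that $D$ is not cohomologous to a constant. There are $a<1$ and $\epsilon>0$ such that, for all large $\omega$ and all $z$ with
\begin{equation}\label{region}
\gamma_0-\epsilon\le\re z\le s_0,\qquad\omega\le|\im z|\le2\omega,
\end{equation}
we have $\|\LL f\|_\W\le\omega\|f\|_\W$ and $\|\LL^2f\|_\W\le\frac12\|f\|_\W$.
\end{proposition}

This implies the strict inequality in Theorem \ref{th:three}. Each word is uniquely a concatenation of elements of $\W$ followed by a possibly empty word $w$ with $\ell_w>1/\omega$. Hence in \eqref{series} we may write
\[
\sum_wL_w=\Big(\sum_{\ell_w>1/\omega}L_w\Big)\sum_{k\ge0}\LL^k .
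\]
The first factor involves words of length $O(\log\omega)$, so it is bounded by $\omega^C$ in the supremum norm. The second converges uniformly on \eqref{region}. By \eqref{data} and analytic continuation,
\[
\Big|\int vR(z)u\,d\vol\Big|\le C\omega^C\|u\|_{C^1}\|v\|_{C^1}
\]
on \eqref{region}. Proposition \ref{pp:res}(2) gives $\gopt\le\gamma_0-\epsilon$.

\section{Oscillatory sums}\label{s:osc}
A subset of $\R$ is \emph{$\nu$-porous on scales $s_1$ to $s_2$} if every interval of length $s\in[s_1,s_2]$ contains an interval of length $\nu s$ disjoint from it. We use the fractal uncertainty principle of \cite{BD} in its form for porous sets; see \cite[\S5]{DJ} and \cite[\S2.4]{DJN}.

\begin{theorem}[Bourgain--Dyatlov]\label{fup}
Given $\nu>0$ and $K\ge1$, there are $\beta_0>0$ and $C$ with the following property. Let $0<\hbar<1$, and let $\Omega_1,\Omega_2\subset[-K,K]$ be closed sets that are $\nu$-porous on scales $K\hbar$ to $1$. If $q\in L^2(\R)$ and $\operatorname{supp}\hat q\subset\hbar^{-1}\Omega_2$, then $\|q\|_{L^2(\Omega_1)}\le C\hbar^{\beta_0}\|q\|_{L^2(\R)}$.
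\end{theorem}

By expansion in an orthonormal basis, the same holds for $\K$-valued $q$.

We call a family $\X\subset\W$ \emph{$(\nu,K)$-porous} if all the sets $U_i\cap\bigcup_{w\in\X}I_w$ and $S_i\cap\{y_w:w\in\X\}$ are $\nu$-porous on scales $K/\omega$ to $1$. Let $\xi$ be real with $\omega\le|\xi|\le2\omega$. Given functions $c_w\in C^a(U_j;\K)$, where $j$ is the last vertex of $w\in\W$, put
\[
Tc=\sum_{w\in\W}e^{-i\xi\tau_w}c_w,\qquad|c|^2=\sum_{w\in\W}\|c_w\|_{C^a}^2 .
\]

\begin{lemma}\label{lm:osc}
{\rm(1)} We have $\|Tc\|_\W\le C\omega^{(1-a)/2}|c|$.

{\rm(2)} Given $\nu$ and $K$, there is $\beta>0$, independent of $a$, with the following property. If $\X$ and $\Y$ are $(\nu,K)$-porous and $c_w=0$ for $w\notin\Y$, then $\|Tc\|_\X\le C\omega^{(1-a)/2-\beta}|c|$.
\end{lemma}

\begin{proof}
We may work on a single component $U_j=[0,1]$. Extend $c_w$ and $\varrho(\cdot,y)$ continuously to $\R$ by constants. This extends $b$, and we extend $\tau_w$ by $\tau_w'=b(\cdot,y_w)$. By the Cauchy--Schwarz inequality,
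\begin{equation}\label{crude}
\sum_w\|c_w\|_{C^a}\le C\omega^{1/2}|c| .
\end{equation}

\emph{Step 1: an $L^2$ bound.} Take $\chi_0\in C_0^\infty(\R)$ with $\chi_0\ge\mathbf 1_{[-1,2]}$. By \eqref{contact}, we have $(\tau_w-\tau_{w'})'=(y_w-y_{w'})\bar\varrho$, where $\bar\varrho(x)$ is the mean of $\varrho(x,\cdot)$ between $y_w$ and $y_{w'}$. Both $\bar\varrho$ and $1/\bar\varrho$ are uniformly bounded in $C^a$. In the variable $\int_0^x\bar\varrho$, the integral below is therefore the Fourier transform of a $C^a$ function with uniformly bounded support. It follows that
\[
\Big|\int\chi_0\,(c_w,c_{w'})_\K\,e^{-i\xi(\tau_w-\tau_{w'})}dx\Big|\le\frac{C\|c_w\|_{C^a}\|c_{w'}\|_{C^a}}{(1+\omega|y_w-y_{w'}|)^a}.
\]
By \eqref{sep}, $\sum_{w'}(1+\omega|y_w-y_{w'}|)^{-a}\le C\omega^{1-a}$. The Schur test gives
\begin{equation}\label{sieve}
\int_{-1}^2\|Tc\|^2dx\le C\omega^{1-a}|c|^2 .
\end{equation}

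\emph{Step 2: linearization.} Put $r=\omega^{-9/10}$. For $x_0\in r\mathbb Z\cap[0,1]$, let
\[
\theta_w(x)=\tau_w(x_0)+b(x_0,y_w)(x-x_0),\qquad P_{x_0}=\sum_we^{-i\xi\theta_w}c_w(x_0).
\]
Since $a\ge9/10$, we have $\omega^{1/2}(\omega r^{1+a}+r^a)\le2\omega^{-1/5}$. Also $|\tau_w'-\theta_w'|\le C|x-x_0|^a$. So \eqref{crude} yields
\begin{equation}\label{err1}
\|Tc(x)-P_{x_0}(x)\|\le C\omega^{-1/5}(1+|x-x_0|/r)^2|c|\qquad(x\in\R).
\end{equation}
Assign each $w'\in\W$ starting at $j$ to one point $x_0$ with $I_{w'}\subset[x_0-2r,x_0+2r]$. After composition with $\phi_{w'}$, three bounds hold:
\begin{itemize}
\item $e^{-i\xi\theta_w}$ has bounded $C^1$ norm;
\item $\xi(\tau_w-\theta_w)$ has $C^1$ norm $O(\omega r^{1+a}+r^a)$;
\item $c_w-c_w(x_0)$ has $C^a$ norm $O(r^a\|c_w\|_{C^a})$.
\end{itemize}
Using \eqref{crude} again, we get
\begin{equation}\label{err2}
\|(Tc-P_{x_0})\circ\phi_{w'}\|_{C^a}\le C\omega^{-1/5}|c| .
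\end{equation}

\emph{Step 3: localization.} Fix a Schwartz function $\chi$ with $|\chi|\ge1$ on $[-2,2]$ and $\operatorname{supp}\hat\chi\subset[-1,1]$. Put $Q_{x_0}(x)=\chi((x-x_0)/r)P_{x_0}(x)$. The function $\sum_{x_0}|\chi((x-x_0)/r)|^2$ is bounded, and its integral outside $[-1,2]$ is $O(r^{10})$. So \eqref{crude}, \eqref{sieve} and \eqref{err1} imply
\begin{equation}\label{Qsum}
\sum_{x_0}\|Q_{x_0}\|_{L^2(\R)}^2\le C\omega^{1-a}|c|^2 .
\end{equation}
The Fourier transform of $Q_{x_0}$ is supported in
\[
\Xi=\{-\xi b(x_0,y_w):c_w\ne0\}+[-1/r,1/r]\subset[-C\omega,C\omega].
\]
Hence $\|Q_{x_0}^{(k)}\|_{L^2}\le C\omega^k\|Q_{x_0}\|_{L^2}$ for $k\le2$. Suppose $w'$ is assigned to $x_0$. The Sobolev inequality on $I_{w'}$, whose length is $\asymp1/\omega\le r$, gives
\[
\omega^{-1}\|P_{x_0}\circ\phi_{w'}\|_{C^1}^2\le C\sum_{k=0}^2\omega^{-2k}\|P_{x_0}^{(k)}\|^2_{L^2(I_{w'})}\le C\sum_{k=0}^2\omega^{-2k}\|Q_{x_0}^{(k)}\|^2_{L^2(I_{w'})}.
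\]
For any $\X\subset\W$, let $\Gamma_{x_0}$ be the union of the $I_{w'}$ with $w'\in\X$ assigned to $x_0$. Together with \eqref{err2}, the last estimate gives
\begin{equation}\label{local}
\|Tc\|_\X^2\le C\sum_{x_0}\sum_{k=0}^2\omega^{-2k}\|Q_{x_0}^{(k)}\|_{L^2(\Gamma_{x_0})}^2+C\omega^{-2/5}|c|^2 .
\end{equation}
Claim (1) follows from \eqref{Qsum} and \eqref{local}.

\emph{Step 4: the gain.} In the situation of (2), put $\hbar=(r\omega)^{-1}=\omega^{-1/10}$. The set $\Omega_1=r^{-1}(\Gamma_{x_0}-x_0)\subset[-2,2]$ is $\nu$-porous on scales $K\hbar$ to $1$. The set $\Omega_2=\omega^{-1}\Xi$ is the $\hbar$-neighborhood of the image of a porous set under $y\mapsto-(\xi/\omega)b(x_0,y)$. The derivative of this map has modulus $\asymp1$. So both sets satisfy the hypothesis of Theorem \ref{fup}, with constants depending only on $\nu$, $K$ and the upper and lower bounds for $|\varrho|$. Applying that theorem to $q(x)=Q_{x_0}^{(k)}(x_0+rx)$, we find
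\[
\omega^{-k}\|Q_{x_0}^{(k)}\|_{L^2(\Gamma_{x_0})}\le C\omega^{-\beta_0/10}\|Q_{x_0}\|_{L^2(\R)} .
\]
Now \eqref{Qsum} and \eqref{local} give (2) with $\beta=\min\{\beta_0/10,1/5\}$.
\end{proof}

\section{The strongly and weakly damped parts}\label{s:damp}
In this section $D$ is not cohomologous to a constant.

\subsection{A damping word}
\begin{lemma}\label{lm:word}
There are a word $o$ and $c_0>0$ such that $\Delta_w\le C-c_0\,n_o(w)$ for all $w$, where $n_o(w)$ is the number of occurrences of $o$ in $w$.
\end{lemma}
\begin{proof}
For a bi-infinite path, let $\Phi$ be the integral of $D-\gamma_0$ over the orbit segment coded by its zeroth letter. This is a H\"older function on the shift space. Its largest integral against an invariant probability is $0$, and some such integral is negative. By the Ma\~n\'e--Conze--Guivarc'h lemma \cite{Bou}, adding the coboundary of a continuous function turns $\Phi$ into a function $\Phi'\le0$. Since $\Phi'\not\equiv0$, we have $\Phi'\le-c_0<0$ on some centered cylinder. Let $o$ be the word defining that cylinder, and sum $\Phi'$ along $w$ in any bi-infinite extension of $w$. This sum differs from $\Delta_w$ by $O(1)$.
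\end{proof}

For $n\ge1$ and $\mathsf P\subset\{1,\dots,n\}$, let $\B(n,\mathsf P)$ be the set of words in $\W$ of length $n$ in which the occurrences of $o$ start exactly at the positions in $\mathsf P$.

\begin{lemma}\label{lm:porous}
The families $\B(n,\mathsf P)$ are $(\nu,K)$-porous, with $\nu$ and $K$ independent of $\omega$, $n$, $\mathsf P$ and $a$.
\end{lemma}
\begin{proof}
By aperiodicity, there is $m$ such that any two vertices are joined by a word of length $m$. Let $I$ be an interval of length $s\in[K/\omega,1]$. We may assume that its middle third meets $I_w$ for some $w\in\B(n,\mathsf P)$, since otherwise that third is the required gap. Let $w'$ be the shortest prefix of $w$ with $\ell_{w'}\le s/3$. Then $I_{w'}\subset I$ and $\ell_{w'}\asymp s$. If $K$ is large, we also have $|w'|+m+|o|\le n$.

Among the extensions of $w'$ by $m+|o|$ letters, one ends with $o$ and another does not. The set $\mathsf P$ prescribes whether $o$ occurs at that position. So one of these two extensions, say $w''$, is a prefix of no word in $\B(n,\mathsf P)$. The interior of $I_{w''}$ is then a gap in $I$ of length $\asymp s$. For the points $y_w$, argue in the same way with suffixes and the images of the maps $\psi_w$.
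\end{proof}

\subsection{Proof of Proposition \ref{pp:main}}
Let $\beta$ be given by Lemma \ref{lm:osc}(2) for these $\nu$ and $K$. For $\delta\in(0,1)$, define the set of weakly damped words by
\[
\B=\{w\in\W:n_o(w)\le\delta\log\omega\}.
\]
It is a disjoint union of families $\B(n,\mathsf P)$. Their number is at most $C_1\log\omega\cdot(eC_1/\delta)^{\delta\log\omega}$. Fix $\delta$ so small that this is $O(\omega^{\beta/4})$. Then fix $a$ close to $1$ and $\epsilon>0$ small, so that
\[
\eta:=C_1\epsilon+(1-a)/2<\tfrac14\min\{c_0\delta,\beta/2\}.
\]
This is possible because $C_1$, $c_0$, $\beta$ and $\delta$ do not depend on $a$.

Write $\LL=\LL_0+\LL_1$, where $\LL_0$ is the sum over $\B$ and $\LL_1$ the sum over $\W\setminus\B$. For $w\in\W$ and $z$ in \eqref{region}, Lemmas \ref{lm:amp} and \ref{lm:word} give
\[
\|c_w\|_{C^a}\le C\omega^{C_1\epsilon-1/2}e^{-c_0n_o(w)}\|f\circ\phi_w\|_{C^a}.
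\]
Therefore, by Lemma \ref{lm:osc}(1),
\[
\|\LL_1f\|_\W\le C\omega^{\eta-c_0\delta}\|f\|_\W,\qquad\|\LL_0f\|_\W\le C\omega^{\eta}\|f\|_\B .
\]
This proves the bound on $\LL$. Next apply Lemma \ref{lm:osc}(2) to each of the $O(\omega^{\beta/2})$ pairs of families that make up $\B$. Summing, we obtain
\[
\|\LL_0f\|_\B\le C\omega^{\eta-\beta/2}\|f\|_\W .
\]
Since $\LL^2=\LL_0^2+\LL_0\LL_1+\LL_1\LL$, we conclude that
\[
\|\LL^2f\|_\W\le C\omega^{2\eta}\big(\omega^{-\beta/2}+\omega^{-c_0\delta}\big)\|f\|_\W\le\tfrac12\|f\|_\W
\]
for large $\omega$. \qed

\section{The entropy bound}\label{s:ent}
We return to arbitrary dimension and prove Theorem \ref{th:ent}. By \eqref{tsujii}, we may assume $\gent<\gamma_0$. Put
\[
\gamma(\theta)=\max_\mu\Big(\mu(D)+\theta\big(h(\mu)-\tfrac12\mu(J)\big)\Big).
\]
Entropy is affine and upper semicontinuous, so the minimax theorem gives $\gent=\min_{0\le\theta\le1}\gamma(\theta)$. As $\gamma(\theta)$ is continuous, it suffices to prove $\gopt\le\gamma(\theta)$ for each $\theta\in(0,1)$ with $\gamma(\theta)<\gamma_0$.

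Take a small $\epsilon>0$ and a smooth real function $\tilde J$ with $|\tilde J-J|\le\theta\epsilon$. For $0\le\re\zeta\le1$, define
\[
V_\zeta=V+\frac{\zeta-\theta}{\theta}\Big(\re V-\tfrac12\tilde J-\gamma(\theta)\Big).
\]
We mark the objects attached to $V_\zeta$ by the subscript $\zeta$. Then $V_\theta=V$, and $\re V_\zeta$ depends only on $\re\zeta$. Direct substitution, with the variational principle in the second case, gives
\begin{align}
\re V_\zeta-\tfrac12J&\le\gamma(\theta)+\epsilon&&(\re\zeta=0),\label{left}\\
\Pr(\re V_\zeta-J)&\le\gamma(\theta)+\epsilon&&(\re\zeta=1).\label{right}
\end{align}

Let $\gamma=\gamma(\theta)+2\epsilon$. Fix $\sigma$ larger than $s_0$, $\gamma+1$ and $1+\sup_{\zeta,M}\re V_\zeta$. For $u,v\in C^\infty(M)$, $\omega\in\R$ and $n\ge1$, consider
\[
G(\zeta)=(\sigma-\gamma)^n\int vR_\zeta(\sigma+i\omega)^nu\,d\vol,\qquad R_\zeta(z)^n=\int_0^\infty\frac{t^{n-1}e^{-zt}}{(n-1)!}\,\L_\zeta^t\,dt .
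\]
The function $G$ is holomorphic in the strip and continuous up to its boundary. Throughout the strip it satisfies
\begin{equation}\label{Gcrude}
|G(\zeta)|\le(\sigma-\gamma)^n\|u\|_{L^2}\|v\|_{L^2}.
\end{equation}

Suppose $\re\zeta=1$. By the volume lemma of Bowen and Ruelle \cite{BR}, the exponential growth rate of $\int|g_\zeta^t|\,d\vol$ is at most $\Pr(\re V_\zeta-J)$. So \eqref{right} gives $|G(\zeta)|\le C\|u\|_\infty\|v\|_\infty$, uniformly in $\zeta$, $n$ and $\omega$.

Suppose $\re\zeta=0$. By \eqref{left} and \eqref{tsujii}, Proposition \ref{pp:res}(1) applies to $V_\zeta$ and $\gamma$. On $\ker\Pi$, the operator $R_\zeta(\sigma+i\omega)^n$ has norm $O((\sigma-\gamma)^{-n})$. The same holds on the finite dimensional range of $\Pi$ once $|\omega|$ is large. Hence $\zeta$ belongs to one of the sets
\[
\mathcal E_m=\big\{\zeta\in i\R:\ |G(\zeta)|\le m\|u\|_{H^m}\|v\|_{H^m}\text{ for all $u$, $v$, $n$ and all $|\omega|\ge m$}\big\}.
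\]
These sets are closed and increase to $i\R$. So the harmonic measure $\delta_m$ of $i\R\setminus\mathcal E_m$, seen from $\theta$ in the strip, tends to $0$.

We integrate $\log|G|$ against harmonic measure, using \eqref{Gcrude} on $i\R\setminus\mathcal E_m$. By subharmonicity, for $m>d+1$,
\[
\|R(\sigma+i\omega)^n\|_{H^m\to H^{-m}}\le C_m(\sigma-\gamma)^{-(1-\delta_m)n}\qquad(n\ge1,\ |\omega|\ge m).
\]
Choose $m$ with $(\sigma-\gamma)^{1-\delta_m}>\sigma-\gamma-\epsilon$. The Taylor series
\[
R(z)=\sum_{n\ge0}(\sigma+i\omega-z)^nR(\sigma+i\omega)^{n+1},\qquad\omega=\im z,
\]
then shows that $R(z):H^m\to H^{-m}$ is uniformly bounded for $\gamma+\epsilon\le\re z\le\sigma$ and $|\im z|\ge m$. Proposition \ref{pp:res}(2) gives $\gopt\le\gamma(\theta)+3\epsilon$, and we let $\epsilon\to0$. \qed

\section{Generic cocycles and generic flows}\label{s:gen}
To prove Theorem \ref{th:gen}, we show that \eqref{thin} is an open and dense condition. Producing maximizing measures of small entropy from the theorem of Bressaud and Quas is an idea of Morris \cite{Mo}; see also Contreras \cite{Co}.

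\subsection{Openness and an entropy estimate}
The time-one maps of all flows $C^1$-close to $F^t$ are entropy-expansive with a common constant $\epsilon_0$. By \cite[Theorem 3.5]{Bo1}, for any of these flows,
\begin{equation}\label{hexp}
m\,h(\mu)\le H_\mu(\mathcal Q)
\end{equation}
whenever the atoms of the finite partition $\mathcal Q$ have diameter at most $\epsilon_0$ in the metric $d_m=\max_{0\le k<m}d(F^k\cdot,F^k\cdot)$. In particular, entropy is jointly upper semicontinuous in the flow and the measure.

The function $J$ depends continuously on the flow. Closed orbits persist, and their measures are dense among invariant measures \cite{Si}. Hence, along a convergent sequence of pairs $(\alpha,V)$, any limit of maximizing measures is maximizing. It follows that the failure of \eqref{thin} is a closed condition on $(\alpha,V)$.

\begin{lemma}\label{lm:ent}
There is a constant $C_2$, valid for all flows $C^1$-close to $F^t$, with the following property. Let $0<\kappa<1/3$, let $n$ be large, and put $r=n^{-1/\kappa}$. If $\mu$ gives mass at least $1-3\kappa$ to the $2r$-neighborhood of a closed orbit of period at most $2n$, then $h(\mu)\le C_2\kappa$.
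\end{lemma}
\begin{proof}
Take $m=\lfloor c\log(1/r)\rfloor$, with $c>0$ so small that $d\le2r$ implies $d_m\le\epsilon_0/3$. The orbit is a union of $Cn$ arcs of $d_m$-diameter at most $\epsilon_0/3$. So its $2r$-neighborhood splits into $Cn$ atoms of $d_m$-diameter at most $\epsilon_0$. The complement splits into $e^{Cm}$ such atoms. Now \eqref{hexp} gives $m\,h(\mu)\le\log(2Cn)+3C\kappa m$.
\end{proof}

Fix $\kappa$ with $C_2\kappa<\frac14\min_\mu\mu(J)$. For flows close enough to $F^t$, every measure as in the lemma then satisfies $h(\mu)<\frac12\mu(J)$.

\subsection{Perturbation of the cocycle}
For a H\"older function on a transitive subshift of finite type, the maximal ergodic average is approximated by periodic orbits of period at most $n$, with an error that is $O(n^{-k})$ for every $k$ \cite{BQ}. Apply this to the integral of $D-\gamma_0$ between returns in Bowen's coding \cite{Bo2}. For large $n$ we obtain closed orbits $p_n$ of period at most $n$, whose measures satisfy
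\[
\mu_{p_n}(D)=\gamma_0-e_n,\qquad e_n=O(n^{-k})\text{ for every }k .
\]
Put $\eta_n=\sqrt{e_n}+e^{-n}$ and $r=n^{-1/\kappa}$. Take $\varphi_n:M\to[0,1]$ equal to $1$ on $p_n$, supported in the $r$-neighborhood of $p_n$, and with $\|\varphi_n\|_{C^k}\le C_kr^{-k}$ for all $k$.

Then $V+\eta_n\varphi_n\to V$ in $C^\infty$. A maximizing measure $\mu$ for this potential satisfies
\[
\gamma_0+\eta_n\mu(\varphi_n)\ge\mu(D+\eta_n\varphi_n)\ge\gamma_0-e_n+\eta_n .
\]
So $\mu(\varphi_n)\ge1-\sqrt{e_n}$, and Lemma \ref{lm:ent} gives \eqref{thin} for large $n$. This proves Theorem \ref{th:gen}(1).

\subsection{Perturbation of the flow}
Let $Y$ be a smooth vector field with small $C^2$ norm, and put $X_\epsilon=X+\epsilon Y$ for $0\le\epsilon\le1$. Let $D_\epsilon$ be its damping function. Let $\Pi_\epsilon$ be the projection onto its unstable bundle along its weak stable bundle.

\begin{lemma}\label{lm:var}
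Let $q_\epsilon$ be the continuation of a closed orbit $q_0$, and let $\mu_\epsilon$ be its measure. Then $q_\epsilon$ lies within distance $C\|Y\|_{C^0}$ of $q_0$, and for $\varphi\in C^1(M)$,
\[
\Big|\frac d{d\epsilon}\mu_\epsilon(\varphi)\Big|\le C\|\varphi\|_{C^1}\|Y\|_{C^0},\qquad
\Big|\frac d{d\epsilon}\mu_\epsilon(D_\epsilon)+\frac12\mu_\epsilon\big(\tr(\Pi_\epsilon\nabla Y)\big)\Big|\le C\|Y\|_{C^0}.
\]
The constant $C$ is independent of $q_0$ and $Y$.
\end{lemma}
\begin{proof}
Fix $\epsilon$, and let $c(t)X_\epsilon$ be the flow component of $Y$ along $q_\epsilon(t)$. By hyperbolicity, the equation
\[
\nabla_t\xi=\nabla_\xi X_\epsilon+Y-cX_\epsilon
\]
has a periodic solution in the sum of the stable and unstable bundles, and $|\xi|+|c|\le C\|Y\|_{C^0}$. To first order in $s$, the orbit $q_{\epsilon+s}$ is the curve $\exp(s\xi(t))$, whose velocity is $(1-sc)X_{\epsilon+s}$. This gives the first two assertions. It also shows that the logarithmic derivative of the period is $O(\|Y\|_{C^0})$.

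The monodromy of $q_{\epsilon+s}$ is that of the linear equation with coefficient $(1-sc)\nabla X_{\epsilon+s}$ along this curve. After parallel transport back to $q_\epsilon$, the $s$-derivative of the coefficient is $\nabla Y+O(\|Y\|_{C^0})$. By Duhamel's formula, the derivative of $\log|\det|$ of the expanding block of the monodromy is the integral of $\tr(\Pi_\epsilon\nabla Y)+O(\|Y\|_{C^0})$ over one period. Dividing by the period, and using the second assertion for $\re V$, we get the last one.
\end{proof}

For $\xi\in T^*M$, define $\mathsf H\xi\in\ker\alpha$ by $d\alpha(\mathsf H\xi,\cdot)=-\xi$ on $\ker\alpha$. For a small real function $\Psi$, the Reeb field of $\alpha/(1+\Psi)$ is
\[
X+Y,\qquad Y=\Psi X+\mathsf H\,d\Psi .
\]
Put $\mathfrak q_\epsilon(\xi)=-\xi(\Pi_\epsilon\mathsf H\xi)$. If $\mathsf H\xi=v_u+v_s$ with $v_u\in E_u$ and $v_s\in E_s$, then $\mathfrak q_0(\xi)=d\alpha(v_s,v_u)$. So at each point there is a covector $\xi$ with $\xi(X)=0$ and $\mathfrak q_0(\xi)=1$. We can therefore cover $M$ by finitely many flow boxes $O_j$ with smooth functions $\sigma_j$ such that
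\[
X\sigma_j=0,\qquad|\mathfrak q_0(d\sigma_j)-1|\le\kappa/2\qquad\text{on }\overline{O_j}.
\]
Let $\{\chi_j\}$ be a subordinate partition of unity.

The functions $\sigma_j$ take at most $Cn$ values on $p_n$ in total. Modulo $r^3$, these values leave a gap of length at least $r^3/(Cn)$. Take a nonnegative rescaled bump function of integral $r^3$ in the middle third of this gap. Let $f_n$ be the $r^3$-periodic function of mean zero for which $1-f_n''$ is that bump. Then $f_n''\le1$ and $|f_n|+|f_n'|\le Cr^3$, and each derivative of $f_n$ is polynomially bounded in $n$. For large $n$, we also have $f_n''=1$ within distance $r^3/n^2$ of each of the values above. Define
\[
\Psi_n=\eta_n\varphi_n\sum_j\chi_j\cdot f_n\circ\sigma_j .
\]
Then $\Psi_n\to0$ in $C^\infty$. The corresponding field $Y$ satisfies $\|Y\|_{C^0}=O(\eta_nr^2)$ and
\[
-\tr(\Pi_\epsilon\nabla Y)=\eta_n\varphi_n\sum_j\chi_j\,f_n''(\sigma_j)\,\mathfrak q_\epsilon(d\sigma_j)+O(\eta_nr).
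\]
For large $n$ we have $|\mathfrak q_\epsilon(d\sigma_j)-1|\le\kappa$. So the right side is at most $\eta_n((1+\kappa)\varphi_n+O(r))$ everywhere. The continuation of $p_n$ stays within $O(\eta_n)$ of $p_n$, so on it the right side is at least $\eta_n(1-\kappa-O(r))$.

Now integrate Lemma \ref{lm:var} over $\epsilon\in[0,1]$. Every closed orbit of $X_1$ is a continuation, so its measure $\mu$ satisfies
\[
\mu(D_1)\le\gamma_0+\tfrac12\eta_n\big((1+\kappa)\mu(\varphi_n)+O(r)\big).
\]
By density, this holds for all invariant measures of $X_1$. On the other hand, the continuation $p_n'$ of $p_n$ satisfies
\[
\mu_{p_n'}(D_1)\ge\gamma_0-e_n+\tfrac12\eta_n\big(1-\kappa-O(r)\big).
\]
Since $e_n/\eta_n\to0$, for large $n$ every maximizing measure of $X_1$ has $\mu(\varphi_n)\ge1-3\kappa$. Lemma \ref{lm:ent}, applied to $p_n'$, gives \eqref{thin} for the form $\alpha/(1+\Psi_n)$. This proves Theorem \ref{th:gen}(2). \qed

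\section{The lower estimate}\label{s:low}
It remains to prove the first assertion of Theorem \ref{th:three}, which we do in any dimension. It rests on the Weyl law of Faure and Tsujii \cite[Theorem 1.7]{FT}. In their notation, the first band of $A$ has edges $\gamma_0^-=\min_\mu\mu(D)$ and $\gamma_0^+=\gamma_0$, and the right edge of the second band satisfies $\gamma_1^+\le\gamma_0-\log\lambda_0$. If $\gamma_1^+<\gamma_0^-$, their theorem implies that the strip $\gamma_0^--\epsilon\le\re z\le\gamma_0^++\epsilon$ contains infinitely many resonances for every $\epsilon>0$.

When $D$ is cohomologous to a constant, $\gamma_0^-=\gamma_0$, so this applies. Every half-plane $\re z>\gamma$ with $\gamma<\gamma_0$ then contains infinitely many resonances. Proposition \ref{pp:res}(1) gives $\gopt\ge\gamma_0$, and equality follows from \eqref{tsujii}. \qed

\end{document}
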